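# Modularity of abelian surfaces over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an abelian surface over a totally real field is modular if its mod 3 Galois representation is surjective and it is ordinary and distinguished at the places above 3. The primes 2 and 3 may decompose in the field in any way, and nothing is assumed about the surface at 2. The main step is a classicality theorem for ordinary $p$-adic Hilbert–Siegel modular forms of weight 2, which allows $p$ to ramify and uses no multiplicity one result.

## 1. Introduction

### 1.1. The main theorems

We prove the following theorem in §6.2.

**Theorem A.** *Let $F$ be a totally real field and $A/F$ an abelian surface with a polarization of degree prime to $3$. Assume that:*

1. *$\bar\rho_{A,3}:G_F\to \mathrm{GSp}_4(\mathbf F_3)$ is surjective;*
2. *at each place $v\mid 3$, $A$ has good ordinary reduction and the characteristic polynomial of Frobenius has distinct roots.*

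*Then $A$ is modular. That is, $L(s,H^1(A))=L(s-\tfrac12,\Pi)$ for a cuspidal automorphic representation $\Pi$ of $\mathrm{GL}_4/F$ which is the transfer of a cuspidal representation of $\mathrm{GSp}_4/F$ of parallel weight $2$.*

Boxer, Calegari, Gee and Pilloni [BCGP25, Thm. A] proved this for $F=\mathbf Q$, under the further hypothesis that $\bar\rho_{A,3}$ is unramified at $2$ with Frobenius polynomial different from $(x^2\pm x+2)^2$. Theorem A removes both that hypothesis and the restriction on the base field. The polarization need not be principal.

The passage to totally real fields is proposed in [BCGP25, §1.1]. The obstacle identified there is the lack of a classicality theorem at primes which do not split completely. The earlier paper [BCGP21] proves that all abelian surfaces over totally real fields are potentially modular. Its lifting theorem requires $p$ to split completely, and requires residual modularity in weight $2$.

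We deduce Theorem A from a statement about Galois representations, which also applies to abelian varieties of arbitrarily large dimension (§7.1). The terminology is explained in §1.6.

**Theorem B.** *Let $F$ be totally real, and let $\rho:G_F\to\mathrm{GSp}_4(\overline{\mathbf Z}_3)$ be continuous, unramified almost everywhere, and of multiplier $\varepsilon^{-1}$. Assume that $\bar\rho$ has image $\mathrm{GSp}_4(\mathbf F_3)$, and that $\rho$ is ordinary of weight $2$ and distinguished at each $v\mid3$. Then $\rho$ is modular.*

Conjecturally every abelian surface over a totally real field is modular. We do not prove this: the hypotheses at $3$ remain. Section 7.2 reduces the case $\mathrm{End}(A_{\overline F})=\mathbf Z$ to residual modularity in regular weight.

### 1.2. The 2–3 switch

The overall plan is due to [BCGP25]. One finds a Jacobian $B$ with the same $3$-torsion as $A$, whose $2$-torsion is essentially the symmetric cube of an icosahedral representation. A $2$-adic lifting theorem shows that $B$ is modular, and a $3$-adic one passes from $B$ to $A$. For us $B$ need only exist over a solvable extension of $F$, and this is why the condition at $2$ disappears.

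Each lifting theorem has two halves. Patching in regular weight places the representation in a Hida family. A classicality theorem then produces a form of weight $2$.

### 1.3. Classicality for ordinary $p$-adic Hilbert–Siegel modular forms

The idea that the Sen operator on completed cohomology measures the failure of a $p$-adic form to be classical is due to Pan [Pan22]. It was developed in [Pil24], [RC22] and [BCGP25], and for Hilbert modular forms in [Jia26]. We use the general results of [BCGP25, §§2–4.7] on Shimura varieties of Hodge type. We replace the part of that paper which is specific to $\mathrm{GSp}_4/\mathbf Q$ by three observations.

First, we consider only the *lowest* Sen eigenvalue. Its generalized eigenspace is supported on the smallest Bruhat cells and can be computed exactly. We therefore need neither higher Hida theory nor sharp slope bounds on the other cells.

Second, we let the weight vary. The projection from étale cohomology to $p$-adic modular forms is then determined by the Galois action. This takes the place of multiplicity one.

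Third, the cohomology realizes a tensor induction of $\rho$, which can be reducible. We show that this happens only in codimension at least two in weight space, and we cross that locus using reflexivity.

### 1.4. An outline of the paper

Section 2 contains computations on the flag variety, and §3 transports them to the Shimura variety. Section 4 proves the classicality theorem and §5 the lifting theorem. Section 6 carries out the switch, and §7 gives two complements.

### 1.5. The work of Arthur

We use Arthur's classification for $\mathrm{GSp}_4$ [Art04, GT19]. Our results depend on it in the same way as those of [BCGP25]; see §1.6 of that paper for its status.

### 1.6. Notation and conventions

Put $d=[F:\mathbf Q]$ and $n=3d$. Fix $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p\cong\mathbf C$. Let $E/\mathbf Q_p$ be a large finite extension with integers $\mathcal O$, and put $C=\mathbf C_p$. The letter $\tau$ denotes an embedding $F\to E$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$, and Sen eigenvalues are the negatives of Hodge–Tate weights.

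**1.6.1. Weights.** We follow [BCGP25, §1.8], but use only weights trivial on the centre, written $(\lambda_1,\lambda_2)$. The positive roots of $\mathrm{GSp}_4$ are
$$\alpha=(1,-1),\qquad \beta=(-2,0),\qquad \gamma=\alpha+\beta,\qquad\delta=2\alpha+\beta .$$
The Siegel parabolic is attached to a cocharacter $\mu$ with $\langle\lambda,\mu\rangle=-(\lambda_1+\lambda_2)/2$. Its unipotent radical has roots $\beta,\gamma,\delta$.

An *algebraic weight* is a tuple $\lambda=(\lambda_{1,\tau},\lambda_{2,\tau})_\tau$ of integers with $\lambda_{1,\tau}\equiv\lambda_{2,\tau}\pmod 2$. It is dominant if $0\ge\lambda_{1,\tau}\ge\lambda_{2,\tau}$ for all $\tau$. Put
$$(h_1,h_2,h_3,h_4)(\lambda_1,\lambda_2)=\Big(\tfrac{\lambda_1+\lambda_2}2-1,\ \tfrac{\lambda_2-\lambda_1}2,\ 1+\tfrac{\lambda_1-\lambda_2}2,\ 2-\tfrac{\lambda_1+\lambda_2}2\Big).$$
The weight $\lambda_0=(1,1)_\tau$ gives $(0,0,1,1)$.

**1.6.2. Galois representations.** Let $\rho:G_F\to\mathrm{GSp}_4(\overline{\mathbf Q}_p)$ be continuous and unramified almost everywhere. Write $r(\rho)$ for its composite with $\mathrm{GSp}_4\to\mathrm{SO}_5$.

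We call $\rho$ *ordinary* at $v\mid p$ if $G_{F_v}$ preserves a full symplectic flag. The characters on the graded pieces are $\chi_1,\dots,\chi_4$, starting from the line. We use the following terms.

- $\rho$ has *weight $\lambda$*, for $\lambda$ dominant, if $\chi_j$ has $\tau$-Hodge–Tate weight $h_j(\lambda_\tau)$.
- $\rho$ is *ordinary of weight $2$* if inertia acts on the two-dimensional step of the flag through a finite quotient. With multiplier $\varepsilon^{-1}$, this makes $\rho|_{G_{F_v}}$ Hodge–Tate.
- $\rho$ is *distinguished* if $\chi_1\ne\chi_2$.

**1.6.3. Automorphic representations.** We consider cuspidal representations $\pi$ of $\mathrm{GSp}_4/F$ with central character $\omega_\pi$ of finite order. Either $\pi$ is *regular*, meaning discrete series of a dominant weight $\lambda$ at infinity, or $\pi$ has *weight $2$*, meaning that it is generated by a holomorphic form of parallel weight $2$. In the second case put $\lambda=\lambda_0$. Ordinarity of $\pi$ is defined in §3.1. We use the following known facts.

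- **(A1)** There is a semisimple four-dimensional $\rho_\pi$ which matches $\mathrm{rec}(\pi_v\otimes|\nu|^{-1/2})$ up to semisimplification at all $v\nmid p$; here $\nu$ is the similitude. If $\rho_\pi$ is irreducible, then $\pi$ transfers to a cuspidal representation of $\mathrm{GL}_4$. Conversely, a cuspidal $\Pi$ for which $L(s,\Pi,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$ is a transfer, and its whole packet is automorphic. See [Mok14, §3], [GT19] and [BCGP21, §§2.7, 2.9].
- **(A2)** For $\lambda$ sufficiently regular, $\pi$ is ordinary if and only if $\rho_\pi$ is ordinary of weight $\lambda$ at all $v\mid p$. The ordinary character of the Jacquet module then corresponds to the smooth parts of the $\chi_j$. This follows from local-global compatibility at $p$; see [BLGGT14, §2.1] and [Ger19, §5].
- **(A3)** Let $G$ be the group of §2.1. Cusp forms on $\mathrm{GSp}_4/F$ restrict to cusp forms on $G$. Every cuspidal representation of $G$ with one of the above weights arises in this way from some $\pi$. See [HS12, Thm. 4.14] and [Pat19, §3.1].

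A representation $\rho$ of multiplier $\varepsilon^{-1}$ is *modular* if $\rho\cong\rho_\pi$ for some $\pi$ of weight $2$ with $\omega_\pi=1$.

## 2. Equivariant sheaves on the flag variety

In this section we compute the lowest eigenspace of the horizontal action on the localization of a Verma module.

### 2.1. The setting

Let $G\subset\mathrm{Res}_{F/\mathbf Q}\mathrm{GSp}_4$ be the subgroup whose similitude lies in $\mathbf G_m$. Its Shimura varieties are of Hodge type, of dimension $n$, with reflex field $\mathbf Q$. The group $G_{\mathbf Q_p}$ is quasi-split for every $p$. So the general results of [BCGP25, §§2–4.7] apply.

Let $T\subset B\subset P$ be the standard torus, Borel and Siegel parabolic. Let $M$ be the Levi of $P$ and $\mathfrak u$ the Lie algebra of its unipotent radical. The flag variety $P\backslash G$ is the union of the Bruhat cells $C_w$, indexed by Kostant representatives $w$. For $x=Pg$ put $\mathfrak u_x=g^{-1}\mathfrak u g$ and $\mu_x=g^{-1}\mu g$; the latter is well defined modulo $\mathfrak u_x$. Put $\mathfrak m_w=w^{-1}\mathfrak m w$. The representatives of length one are the reflections $s_\tau$ in the roots $\beta_\tau$.

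Let
$$\widehat\Lambda=E[[\lambda_{1,\tau}-1,\ \lambda_{2,\tau}-1]]_\tau ,$$
with maximal ideal $\mathfrak a$ and universal weight $\boldsymbol\lambda$. Define
$$\kappa_w(\lambda)=-\langle\lambda,w^{-1}\mu\rangle-(n-\ell(w))=\sum_\tau\big(-1-h_{4-\ell(w_\tau)}(\lambda_\tau)\big). \tag{2.1.1}$$
The elements $\boldsymbol\kappa_w=\kappa_w(\boldsymbol\lambda)$ of $\widehat\Lambda$ are pairwise distinct. Put $\kappa=\kappa_1(\lambda_0)=-2d$. Then $\kappa_w(\lambda_0)\ge\kappa$, with equality exactly when $w$ lies in the group $W_0$ generated by the $s_\tau$.

### 2.2. Lie algebra homology

For a $\widehat\Lambda$-module $N$ of finite length, put $M_N=U(\mathfrak g)\otimes_{U(\mathfrak b)}N^\vee$, where $\mathfrak b$ acts through $\boldsymbol\lambda$. Thus $M_E$ is the Verma module of weight $\lambda_0$.

**Lemma 2.2.1.** *The group $H_i(\mathfrak u_w,M_N)$ vanishes for $i>n-\ell(w)$. The generalized eigenvalues of $-w^{-1}\mu$ on it lie in $\kappa_w(\lambda_0)+\mathbf Z_{\ge0}$.*

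*The generalized eigenspace for $\kappa_w(\lambda_0)$ is concentrated in degree $n-\ell(w)$, and $-w^{-1}\mu$ acts on it as $\boldsymbol\kappa_w$. For $N=E$ it is the Verma module of $\mathfrak m_w$ whose highest weight is $\lambda_0$ plus the sum of the roots in $\mathfrak u_w\cap\mathfrak b$.*

*The assertions for $N=E$ hold for every algebraic weight in place of $\lambda_0$.*

*Proof.* The algebra $\mathfrak u_w$ is abelian, and $M_N$ is free over $U(\mathfrak u_w\cap\bar{\mathfrak b})$. So the homology is computed by
$$\textstyle\bigwedge^\bullet(\mathfrak u_w\cap\mathfrak b)\otimes M_N/(\mathfrak u_w\cap\bar{\mathfrak b})M_N .$$
The $n-\ell(w)$ roots of $\mathfrak u_w\cap\mathfrak b$ pair to $1$ with $w^{-1}\mu$. The second factor has a PBW basis built from the negative roots outside $\mathfrak u_w$. These pair to $0$ if they belong to $\mathfrak m_w$, and to $-1$ otherwise.

Hence the largest eigenvalue of $w^{-1}\mu$ occurs only in the top exterior power, tensored with monomials in the negative roots of $\mathfrak m_w$. There $w^{-1}\mu$ acts as $-\boldsymbol\kappa_w$. For $N=E$ this space has the character of the stated Verma module. It contains that module by [BCGP25, Thm. 2.3.19(3)], so the two are equal. ∎

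### 2.3. Localization

Let $\mathcal C^{\rm la}$ be the equivariant sheaf of [BCGP25, §3.2]. Its fibre at $x$ consists of the germs at $1$ of analytic functions on $G$ which are left invariant under $\mathfrak u_x$. It has a linear action of $\mathfrak g$ by right translation. It also has the commuting operator
$$(\Theta f)(g)=\tfrac{d}{du}f(\exp(-u\mu_x)g)\big|_{u=0}.$$
Let $K_N=C^\bullet(\mathfrak b,\mathcal C^{\rm la}\otimes N)$ be the Chevalley–Eilenberg complex, with $\mathfrak b$ acting on $N$ by $-\boldsymbol\lambda$.

We write $\mathrm{HCS}_w$ for the exact contravariant functor of [BCGP25, §3.4]. It takes an object of category $\mathcal O$ for $\mathfrak m_w$ to a $(\mathfrak g,B)$-equivariant sheaf on the dagger neighbourhood $C_w^\dagger$. The fibre of this sheaf at $w$ is the dual of the completion of the object.

**Proposition 2.3.1.** *On $C_w^\dagger$, the sheaf $\mathcal H^i(K_N)$ is the equivariant sheaf whose fibre at $w$ is the dual of the completion of $H_i(\mathfrak u_w,M_N)$. The operator $\Theta$ is induced by $-w^{-1}\mu$.*

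*Proof.* For $N=E$, and for any algebraic weight, this is [BCGP25, Thm. 3.5.11, Prop. 3.4.19].

For general $N$, let $B$ act trivially on $N$. The linear form $\boldsymbol\lambda$ on $\mathfrak b$ is $B$-invariant, so $K_N$ is still a complex of $(\mathfrak g,B)$-equivariant sheaves. It is therefore determined by its fibre at $w$ [BCGP25, Prop. 3.3.11]. The comparison between algebraic and completed homology [BCGP25, Thm. 2.3.32] is natural in the module. By induction on the length of $N$, it is a quasi-isomorphism for $M_N$. With these two inputs the proof of [BCGP25, Thm. 3.5.11] applies unchanged. ∎

Consequently the generalized $\kappa$-eigensheaf of $\Theta$ on $\mathcal H^i(K_N)|_{C_w^\dagger}$ vanishes unless $w\in W_0$ and $i=n-\ell(w)$. In that case call it $H_{w,N}$. It is exact in $N$, and $\Theta$ acts on it as $\boldsymbol\kappa_w$.

Put $H_w=H_{w,E}$, and let $\eta=(-2,-2)_\tau$, a character of $M$. Then $H_w$ is $\mathrm{HCS}_w$ of the Verma module of weight $w^{-1}\eta$. That module has a one-dimensional quotient, which gives an inclusion
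$$i_w:L\hookrightarrow H_w .$$
Here $L$ is the $G$-equivariant line bundle which defines forms of weight $2$. The image of $i_w$ is the subsheaf killed, at each point $x$, by the derived algebra of the stabilizer $\mathfrak p_x$. Its cokernel is again in the image of $\mathrm{HCS}_w$.

### 2.4. Extending along a Schubert curve

Let $\widetilde K=C^\bullet(\mathfrak b\oplus E,\mathcal C^{\rm la})$. Here $\mathfrak b$ acts as in $K_E$, and $1\in E$ acts as $\Theta-\kappa$. This is the shifted cone of $\Theta-\kappa$ on $K_E$.

Fix $s=s_\tau$. By §2.3, $\mathcal H^n(\widetilde K)$ restricts to $H_1$ on $C_1^\dagger$ and to $H_s$ on $C_s^\dagger$. Let $\mathcal U=P\backslash P\overline U$ be the big cell around the point $C_1$, where $\overline U$ is the opposite unipotent radical. The next result is the counterpart, for the smallest cells, of [BCGP25, Thm. 3.6.9].

**Proposition 2.4.1.** *There is a linear $\mathfrak g$-equivariant map $c:L|_{\mathcal U}\to\widetilde K^n|_{\mathcal U}$ with $dc=0$. It induces a nonzero constant multiple of $i_1$ on $C_1^\dagger$, and a nonzero constant multiple of $i_s$ on $(C_s\cap\mathcal U)^\dagger$.*

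*Proof.* Define $f_0$ on $P\overline U$ by $f_0(um\bar u)=\eta(m)$. For $x=Pg_0\in\mathcal U$, the germ $g\mapsto f_0(g_0g)$ spans a line in $\mathcal C^{\rm la}_x$ depending only on $x$. These lines give a $\mathfrak g$-equivariant embedding $L|_{\mathcal U}\subset\mathcal C^{\rm la}$. On its image, $\mathfrak m$ acts by right translation through $\eta$, and $\Theta=-\langle\eta,\mu\rangle=\kappa$.

Let $\mathrm{pr}:\mathfrak b\oplus E\to\mathfrak u$ be the projection along the subalgebra $\mathfrak l=(\mathfrak b\cap\mathfrak m)\oplus E$. Fix a volume form $\det$ on $\mathfrak u$, and put
$$c(f)(Y_1,\dots,Y_n)=\det(\mathrm{pr}\,Y_1,\dots,\mathrm{pr}\,Y_n)\,f .$$
Since $\mathfrak u$ is an ideal of dimension $n$, $dc(f)$ can be nonzero only on tuples with exactly one entry in $\mathfrak l$. On such a tuple it is given by the action of that entry on $\det\otimes f$. This action is zero, because $\eta$ is $\lambda_0$ plus the sum of the roots of $\mathfrak u$. So $dc=0$.

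The induced maps to $H_1$ and $H_s$ are linear and equivariant. Their images are therefore killed by the derived algebras of the stabilizers. So they have the form $a_1i_1$ and $a_si_s$, for functions $a_1,a_s$ killed by $\mathfrak g$. As $C_s\cap\mathcal U\cong\mathbf G_m$ is connected, both functions are constant. It remains to show that $c(f)$ is not a coboundary in the fibres.

At $x=C_1$, restrict cochains to $\mathfrak u$ and evaluate germs at $1$. This sends $c(f)$ to a nonzero element of $H^n(\mathfrak u,E)$. So $a_1\neq 0$.

Now take $x=Ps u_1\in C_s\cap\mathcal U$, where $u_1=\exp(X_{\beta_\tau})$. Consider the subalgebra
$$\mathfrak s=\{(X,z)\in\mathfrak b\oplus E: X\in z\mu_x+\mathfrak u_x\}=\mathrm{Ad}(u_1^{-1})\big((\mathfrak u_s\cap\mathfrak b)\oplus E\,(s\mu,1)\big),$$
which has dimension $n$. For $(X,z)\in\mathfrak s$ and any germ $f$, the germ $Xf+z\Theta f$ vanishes at $1$. So evaluation at $1$ is $\mathfrak s$-equivariant for the character
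$$\xi(X,z)=-\lambda_0(X)-z\kappa .$$
Because $\kappa=\kappa_s(\lambda_0)$, we have $\xi(s\mu,1)=n-1$. Hence $\xi$ is the trace of the adjoint action of $\mathfrak s$. The last differential of $C^\bullet(\mathfrak s,\xi)$ is therefore zero.

It suffices to check that $\mathrm{pr}:\mathfrak s\to\mathfrak u$ is bijective. The map $\mathrm{pr}\circ\mathrm{Ad}(u_1^{-1})$ is the identity on the factors of $\mathfrak u$ away from $\tau$. It sends $X_{\alpha_\tau}$, $X_{\delta_\tau}$ and $(s\mu,1)$ to nonzero multiples of $X_{\gamma_\tau}$, $X_{\delta_\tau}$ and $X_{\beta_\tau}$ respectively. So $a_s\ne0$. ∎

## 3. $p$-adic Eichler–Shimura theory in the lowest Sen weight

We now construct a map from Hida's étale cohomology to $p$-adic modular forms, and give a criterion for its values to be classical.

### 3.1. Hida theory

Fix a neat tame level $K^p$ and a principal congruence subgroup $I\subset G(\mathbf Z_p)$ of level at least $p^2$. Write $I\cap B=B_0=T_0N_0$, and let $Z_0$ be the group of scalars in $T_0$. Put $\Lambda=\mathcal O[[T_0/Z_0]]$. The completion of $\Lambda[1/p]$ at $\lambda_0$ is $\widehat\Lambda$.

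Fix $t\in T(\mathbf Q_p)$ on which every positive root has positive valuation, and put
$$U=\sum_{u\in N_0/tN_0t^{-1}}ut .$$
The superscript "ord" denotes the slope zero part for $U$. A representation $\pi$ of weight $\lambda$ is *ordinary* if $\lambda(t)U$ has a unit eigenvalue on $\pi_p^{B_0}$ for small enough $I$. Let $\mathbf H$ be the spherical Hecke algebra of $G$ over $\mathcal O$, away from a finite set $S$ containing $p$ and the bad primes.

Let $\mathcal E$ and $\mathcal E_c$ be the complexes of completed cohomology and of completed cohomology with compact support. For a $\Lambda[1/p]$-module $N$ of finite length and $?\in\{\emptyset,c\}$, put
$$\mathsf H^i_?(N)=H^i\big(R\Gamma(\mathfrak b,\mathcal E_?^{\rm la}\otimes N)\big)^{B_0}.$$
Here $T_0$ acts on $N$ by the inverse of the tautological character, and $t$ acts trivially on $N$.

A triangulation represents $\mathcal E_?$ by a bounded complex of finite sums of copies of $C(I,E)$. So $\mathsf H^i_?(N)$ is the cohomology at level $K^pI$ with coefficients in a locally analytic induction from $B_0$. On the coefficients, $U$ preserves unit balls and contracts $I/B_0$. The usual theory [Hid98; TU99; Urb11, §§3–4; Han17, §§2–3] gives the following, compatibly with $G_{\mathbf Q}$ and $\mathbf H$.

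- **(H1)** $\mathsf H^i_?(N)$ has slope decompositions for $U$, and all slopes are $\ge0$.
- **(H2)** There are perfect complexes $P_?$ over $\Lambda$ with $H^i(P_?\otimes^L_\Lambda N)=\mathsf H^i_?(N)^{\rm ord}$.
- **(H3)** At a dominant weight $\lambda$, this is the ordinary part of the cohomology at level $K^pI$ of the algebraic local system $V_\lambda^\vee$.

### 3.2. The map to $p$-adic modular forms

Let $\mathrm{Sh}$ be the toroidal compactification over $C$ at infinite level at $p$, with boundary $\partial$. Let $S_w$ be the preimage of $C_w$ under the Hodge–Tate period map. Write $H^i_w$ for the cohomology of a sheaf on $S_w$ extended by zero. We use the following results of [BCGP25].

- **(S1)** There is a functor $\mathrm{VB}$ from equivariant sheaves on the flag variety to sheaves on $\mathrm{Sh}$, defined locally from the $\mathfrak g$-action. It is exact on the sheaves of §2 and compatible with restriction to the $C_w^\dagger$. It sends $\mathcal C^{\rm la}$ to $\mathcal O^{\rm la}$, and $L$ to the sheaf $\omega$ of weight $2$ forms of finite level (Thms. 4.5.4, 4.5.20, Lem. 4.6.5).
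- **(S2)** $R\Gamma(\mathrm{Sh},\mathcal O^{\rm la})=\mathcal E^{\rm la}\widehat\otimes C$ and $R\Gamma(\mathrm{Sh},\mathcal O^{\rm la}(-\partial))=\mathcal E_c^{\rm la}\widehat\otimes C$. The operator $\Theta$ induces the Sen operator (Thms. 4.4.1, 4.5.23, 4.7.1).
- **(S3)** Let $\mathcal F$ be in the image of $\mathrm{VB}\circ\mathrm{HCS}_w$. Then $H^i_w(\mathcal F)=0$ for $i<\ell(w)$, and $H^i_w(\mathcal F(-\partial))=0$ for $i>\ell(w)$ (Thm. 4.6.45). The $B_0$-invariants of these groups have slope decompositions with finite-dimensional pieces (Thms. 4.6.56–58 and their proofs, based on [BP21]).

We use the same letters for the sheaves of §2 and their images under $\mathrm{VB}$. By (S2), $K_N$ computes $\mathsf H^\bullet(N)\widehat\otimes C$ after taking $B_0$-invariants. The complex $K_N(-\partial)$ does the same for $\mathsf H_c^\bullet(N)$.

For $N$ of finite length over $\widehat\Lambda$, let $\mathcal D_?(N)$ be the generalized $\kappa$-eigenspace of $\Theta$ on $\mathsf H^n_?(N)^{\rm ord}\otimes_E C$. Put
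$$\mathcal M(N)=H^0(S_1,H_{1,N})^{B_0,\rm ord}\ \supset\ \mathcal S(N)=H^0(S_1,H_{1,N}(-\partial))^{B_0,\rm ord}.$$
Restriction to the closed stratum $S_1$ gives compatible $\mathbf H$-equivariant maps
$$\varphi:\mathcal D(N)\to\mathcal M(N),\qquad \mathcal D_c(N)\to\mathcal S(N).$$
A hat denotes the limit over $N=\widehat\Lambda/\mathfrak a^k$. This limit is a module over $\Lambda_C=\widehat\Lambda\widehat\otimes_E C$.

**Proposition 3.2.1.**

1. *$\widehat{\mathcal D}$ and $\widehat{\mathcal M}$ are finite reflexive $\Lambda_C$-modules.*
2. *$\widehat{\mathcal S}$ is free, $\widehat{\mathcal S}/\mathfrak a=\mathcal S(E)$, and $\widehat{\mathcal D}_c\to\widehat{\mathcal S}$ is surjective.*
3. *We have $\varphi\Theta=\boldsymbol\kappa_1\varphi$, and $\prod_{w\neq1}(\Theta-\boldsymbol\kappa_w)$ kills $\ker\varphi$.*
4. *The ordinary $B_0$-invariant cusp forms of weight $2$ embed in $\mathcal S(E)$.*

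*Proof.* Filter $\mathrm{Sh}$ by the strata $S_w$. In the $\kappa$-eigenspace, $S_w$ contributes $H^{j}_w(H_{w,N})$ in total degree $n-\ell(w)+j$. By dévissage in $N$, (S3) applies to $H_{w,N}$. So the $\kappa$-eigenspace vanishes in degrees below $n$, and $\mathcal D$ is left exact. The functor $\mathcal M$ is also left exact.

Any left exact $\widehat\Lambda$-linear functor $\Phi$ with values in finite-dimensional $C$-spaces satisfies
$$\Phi(N)=\mathrm{Hom}(N^\vee,J),\qquad J=\varinjlim_k\Phi\big((\widehat\Lambda/\mathfrak a^k)^\vee\big).$$
The Matlis dual $Q$ of $J$ is finite over $\Lambda_C$, and $\widehat\Phi=\mathrm{Hom}(Q,\Lambda_C)$. This proves (1).

For (2), $\mathcal H^i(K_N)$ vanishes on $S_w$ when $i>n-\ell(w)$. By (S3), no stratum contributes to the cohomology of $K_N(-\partial)$ in degrees above $n$, and $S_1$ has no higher cuspidal cohomology. Thus
$$H^n(\mathrm{Sh},K_N(-\partial))\twoheadrightarrow H^0(S_1,H_{1,N}(-\partial)), \tag{3.2.2}$$
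and $\mathcal S$ is exact. Exactness makes $\mathcal S(\widehat\Lambda/\mathfrak a^k)$ free over $\Lambda_C/\mathfrak a^k$, with reduction $\mathcal S(E)$. Taking ordinary parts in (3.2.2) and passing to the limit gives (2).

For (3), $\Theta$ acts as $\boldsymbol\kappa_w$ on $H_{w,N}$. The kernel of $\varphi$ is filtered by subquotients of the groups $H^{\ell(w)}_w(H_{w,N})$ with $w\ne1$.

For (4), restriction of sections of $\omega$ to $S_1$ is injective, since $H^0_w(\omega)=0$ for $w\neq1$. The torus acts on the cochain $\det\otimes f_0$ of §2.4 through $\lambda_0$. So $U$ acts on $\omega\subset H_1$ as $\lambda_0(t)$ times the usual Hecke operator. ∎

### 3.3. A criterion for classicality

**Theorem 3.3.1.** *Let $x\in\mathcal D(E)$ satisfy $\Theta x=\kappa x$, and suppose that $f=\varphi(x)$ lies in $\mathcal S(E)$. Then $f$ extends to a section of $\omega$ on $\mathrm{Sh}$.*

*Proof.* We first show that $f$ is a section of $\omega\subset H_1$. Let $H_1^\tau$ be the analogue of $H_1$ for the weight $\lambda_0-\alpha_\tau$. The presentation of the character $\eta$ by Verma modules gives an exact sequence
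$$0\to\omega\to H_1\to\bigoplus_\tau H_1^{\tau}.$$
Its $\tau$-component is induced by the map of Verma modules given by $X_{-\alpha_\tau}$. So it multiplies eigenvalues of $U$ by $\alpha_\tau(t)^{-1}$, and it sends $f$ into the part of negative slope.

The proof of (3.2.2) applies equally in weight $\lambda_0-\alpha_\tau$. By (H1), $H^0(S_1,H_1^\tau(-\partial))^{B_0}$ therefore has no negative slopes. Hence $f\in H^0(S_1,\omega)$.

Next fix $s=s_\tau$, and put $Y=S_1\cup S_s$, a closed subset of $\mathrm{Sh}$. By Proposition 2.4.1, the map $c$ over $\mathcal U$ and the map $a_si_s$ over $C_s$ glue to an injection
$$\psi:\omega|_Y\to\mathcal H^n(\widetilde K)|_Y .$$
Let $\mathcal Q$ be its cokernel. It restricts to $H_1/\omega$ on $S_1$ and to $H_s/\omega$ on $S_s$.

Since $(\Theta-\kappa)x=0$, the class $x$ lifts to $H^n(\mathrm{Sh},\widetilde K)$. The lift defines a section $y$ of $\mathcal H^n(\widetilde K)$ over $Y$, and $y|_{S_1}=f$. The image of $y$ in $\mathcal Q$ vanishes on $S_1$. It therefore lies in $H^0_s(H_s/\omega)$, which is zero by (S3). So $y$ is in the image of $\psi$, and $f$ extends to $Y$.

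The sets $Y$ for different $\tau$ meet only in $S_1$. So $f$ extends to the union of the strata of length at most one. The obstruction to extending further is built from the groups $H^1_w(\omega)$ with $\ell(w)\ge2$, and these vanish by (S3). ∎

## 4. A classicality theorem

We now determine the Galois action on the cohomology of a Hida family near a given point. This will produce a class to which Theorem 3.3.1 applies.

### 4.1. Statement

Let $\mathbf V$ be the image of $H^n(P_c)$ in the maximal $\Lambda$-torsion-free quotient of $H^n(P)$. Let $\mathbf T$ be the image of $\mathbf H\otimes\Lambda$ in $\mathrm{End}(\mathbf V)$.

Over a nonempty open subset $\Omega\subset\mathrm{Spec}\,\Lambda[1/p]$, the module $\mathbf V$ is locally free and its formation commutes with specialization. For sufficiently regular $\lambda\in\Omega$, its fibre is the ordinary part of interior cohomology, by (H3). In such weights interior cohomology is cuspidal, so $\mathbf H$ acts semisimply on it.

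We call the points of $\mathbf T$ over these weights *classical*. They are Zariski dense, and $\mathbf T$ is reduced. By (A3), each classical point comes from an ordinary regular $\pi$.

A representation $\rho$ of multiplier $\varepsilon^{-1}$ determines a character of $\mathbf H$. We say that $\rho$ *lies in a Hida family* if, for some $K^p$, $S$ and $I$, this character together with $\lambda_0$ defines a point of $\mathbf T$.

**Theorem 4.1.1.** *Let $p$ be any prime with $[F_v:\mathbf Q_p]\ge2$ for all $v\mid p$. Let $\rho:G_F\to\mathrm{GSp}_4(E)$ have multiplier $\varepsilon^{-1}$, and assume that:*

1. *the Zariski closure of its image contains $\mathrm{Sp}_4$;*
2. *it is ordinary of weight $2$ and distinguished at each $v\mid p$;*
3. *it lies in a Hida family.*

*Then $\rho$ is modular.*

The condition on the local degrees will be removed by base change in §5. For the rest of §4 we assume the hypotheses of the theorem.

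Let $\mathbb T$ be the completion of $\mathbf T[1/p]$ at the point given by $\rho$, with maximal ideal $\mathfrak n$. Put $V=\mathbf V\otimes_{\mathbf T}\mathbb T\ne0$. The ring $\mathbb T$ is reduced, and it is finite and torsion-free over $\widehat\Lambda$. For a finite torsion-free $\widehat\Lambda$-module $X$, write
$$X^{**}=\bigcap_{\operatorname{ht}\mathfrak q=1}X_{\mathfrak q}$$
for its reflexive hull. In particular $\mathbb T^{**}$ is a finite reduced $\mathbb T$-algebra.

### 4.2. The Galois representation over the Hecke algebra

By the Satake isomorphism, the traces $\operatorname{tr}r(\rho_\pi)(\mathrm{Frob}_v)$ are eigenvalues of elements of $\mathbf H$. So they interpolate to a continuous five-dimensional pseudocharacter with values in $\mathbf T$.

Since $r(\rho)$ is absolutely irreducible, this pseudocharacter is the trace of a deformation $r_{\mathbb T}$ of $r(\rho)$ to $\mathbb T$ [Rou96]. The deformation is self-dual with trivial determinant, so it takes values in $\mathrm{SO}_5$. The map $\mathrm{GSp}_4\to\mathrm{SO}_5\times\mathbf G_m$ is étale in characteristic zero. So there is a unique deformation
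$$\rho_{\mathbb T}:G_F\to\mathrm{GSp}_4(\mathbb T)$$
of $\rho$ with multiplier $\varepsilon^{-1}$ and $r(\rho_{\mathbb T})=r_{\mathbb T}$.

Put $a_\tau=\boldsymbol\lambda_{2,\tau}-2$ and $b_\tau=\boldsymbol\lambda_{1,\tau}-1$. Modulo $\mathfrak a$ these are $-1$ and $0$.

**Lemma 4.2.1.** *For each $v\mid p$, the group $G_{F_v}$ preserves a symplectic flag of $\rho_{\mathbb T}\otimes\mathbb T^{**}$ with free graded pieces. The $j$-th piece has $\tau$-Hodge–Tate–Sen weight $h_j(\boldsymbol\lambda_\tau)$.*

*Proof.* By (A2) and class field theory, there are an open subgroup $I'$ of inertia, normal in $G_{F_v}$, and $G_{F_v}$-invariant characters $\psi_1,\dots,\psi_5:I'\to\Lambda^\times$ with the following property. At each classical point, $r(\rho_\pi)|_{I'}$ is upper triangular with diagonal $(\psi_j)$. The weights of the $\psi_j$ are $a_\tau,b_\tau,0,-b_\tau,-a_\tau$.

By density, $g\in I'$ has characteristic polynomial $\prod_j(X-\psi_j(g))$ on $r_{\mathbb T}$, and
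$$(r_{\mathbb T}(g_1)-\psi_1(g_1))\cdots(r_{\mathbb T}(g_5)-\psi_5(g_5))=0\qquad(g_j\in I').$$
The last identity can be tested on traces, because $r_{\mathbb T}(G_F)$ spans the matrix algebra.

Let $\mathfrak r$ be a minimal prime of $\mathbb T$, with residue field $k$. Let $J_j\subset k[I']$ be the kernel of $\psi_j$. The $\psi_j$ are distinct over $k$. So the spaces $J_{j+1}\cdots J_5\,k^5$ form the unique $I'$-stable flag with graded pieces $\psi_1,\dots,\psi_5$. By uniqueness this flag is self-dual and $G_{F_v}$-stable. It gives a stable symplectic flag of $\rho_{\mathbb T}\otimes k$.

Since $\rho$ is distinguished, some $g_v\in G_{F_v}$ has four distinct eigenvalues on $\rho$. By Hensel's lemma it has an eigenbasis $e_1,\dots,e_4$ over $\mathbb T$, with $e_j$ corresponding to $\chi_j$. The flag over $k$ is spanned by these vectors in some order, so it is defined over $\mathbb T/\mathfrak r$. Its graded pieces have weights $h_j(\boldsymbol\lambda_\tau)$, as these are determined by the $\psi_j$ and the multiplier. Reducing modulo $\mathfrak n$ shows that the order is $(e_1,e_2,e_3,e_4)$ or $(e_2,e_1,e_4,e_3)$.

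Suppose that a prime $\mathfrak p$ contains minimal primes of both kinds. Modulo $\mathfrak p$, the line spanned by $e_1$ has weight $h_1$ and also weight $h_2$. Thus $b_\tau=h_1-h_2$ lies in $\mathfrak p$ for every $\tau$ above $v$. So $\mathfrak p\cap\widehat\Lambda$ has height at least $[F_v:\mathbf Q_p]\ge2$.

The idempotents separating the two kinds of minimal primes therefore lie in $\mathbb T_{\mathfrak q}$ for all $\mathfrak q$ of height one. Hence they lie in $\mathbb T^{**}$. On each resulting factor the corresponding coordinate flag is stable, because $\mathbb T^{**}$ is reduced. ∎

Let $\widetilde F$ be the Galois closure of $F$. Let $\rho_{\mathbb T}^\tau$ be the conjugates of $\rho_{\mathbb T}$, regarded as representations of $G_{\widetilde F}$.

**Lemma 4.2.2.** *Let $\Gamma\subset G_{\widetilde F}$ be open, and let $\mathfrak p$ be a prime of $\mathbb T$ with $\operatorname{ht}(\mathfrak p\cap\widehat\Lambda)\le1$. Then $(\rho^\tau_{\mathbb T})_\tau(\Gamma)$ is Zariski dense in $G$ over the residue field of $\mathfrak p$.*

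*Proof.* Modulo $\mathfrak n$, each $r_{\mathbb T}^\tau(\Gamma)$ is infinite and acts absolutely irreducibly on $\mathfrak{so}_5$. Both properties then hold modulo $\mathfrak p$, so $r_{\mathbb T}^\tau(\Gamma)$ is dense in $\mathrm{SO}_5$.

Suppose that the image in $\prod_\tau\mathrm{SO}_5$ is not dense. The group $\mathrm{SO}_5$ is simple and has only inner automorphisms. So Goursat's lemma gives $\sigma\ne\tau$ for which $r^\sigma_{\mathbb T}$ and $r^\tau_{\mathbb T}$ have the same trace on $\Gamma$ modulo $\mathfrak p$. They are then isomorphic over $\mathbb T/\mathfrak p$, and have the same Sen polynomial.

By Lemma 4.2.1, the Sen polynomial of $r^\tau_{\mathbb T}$ is $X(X^2-a_\tau^2)(X^2-b_\tau^2)$. So $\mathfrak p$ contains $a_\sigma-a_\tau$ and one of $b_\sigma\pm b_\tau$. This contradicts the bound on the height.

The closure therefore contains $\prod_\tau\mathrm{Sp}_4$. The common multiplier has infinite order, so the closure is $G$. ∎

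### 4.3. The Eichler–Shimura relation and semisimplicity

The next lemma is a form of the results of Boston–Lenstra–Ribet [BLR91] and Nekovář [Nek18]. We need it over an abstract field, so we include the proof.

**Lemma 4.3.1.** *Let $k$ be algebraically closed of characteristic zero. Let $H$ be a connected reductive group over $k$ and $W$ an irreducible minuscule representation of $H$. Let $\Gamma\to H(k)$ have dense image, and let $X$ be a finite-dimensional representation of $\Gamma$. Suppose that each $g\in\Gamma$, acting on $X$, is killed by its characteristic polynomial on $W$. Then $X\cong W^m$ for some $m$.*

*Proof.* The relation persists on the Zariski closure $\widetilde H$ of $\Gamma$ in $H\times\mathrm{GL}(X)$. So the kernel $R$ of $\widetilde H\to H$ is unipotent, and $\widetilde H=R\rtimes H$.

The relation also shows that every weight of $X$ is a weight of $W$. As $W$ is minuscule, $X|_H\cong W^m$. So the centre of $H$ acts trivially on $\mathrm{Lie}\,R\subset\mathrm{End}(X)$. If $R\ne1$, it follows that $\mathrm{Lie}\,R$ contains a vector $Y\ne0$ of weight zero.

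Take $h$ in the maximal torus with distinct eigenvalues on $W$. Then $h\exp(Y)$ is killed by a separable polynomial but is not semisimple. This is a contradiction, so $R=1$. ∎

Put
$$W=\varepsilon^{-d}\otimes\bigotimes_\tau\rho_{\mathbb T}^\tau ,$$
a free $\mathbb T$-module of rank $4^d$.

**Proposition 4.3.2.** *There are an open subgroup $\Gamma\subset G_{\widetilde F}$ and a $\mathbb T^{**}$-module $N\ne0$, torsion-free over $\widehat\Lambda$, such that $V^{**}\cong W\otimes_{\mathbb T}N$ as $\mathbb T[\Gamma]$-modules. Here $\Gamma$ acts trivially on $N$.*

*Proof.* Replace $\mathbf T$ by the union of its components through our point, which does not change $\mathbb T$. The scalars in $G$ act on it by operators of finite order, so they act trivially. At a classical point we therefore have $\omega_\pi|_{\mathbf A_{\mathbf Q}^\times}=1$.

Let $\ell\notin S$ split completely in $F$. At a classical point, the Hecke polynomial at $\ell$ is the characteristic polynomial of $\mathrm{Frob}_\ell$ on $\varepsilon^{-d}\otimes\bigotimes_\tau\rho_\pi^\tau$. This polynomial kills $\mathrm{Frob}_\ell$ on the cohomology, by the congruence relation [Wed00] and the comparison with the special fibre [LS18].

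By density of the classical points and by Chebotarev's theorem, we obtain a continuous pseudocharacter $\theta:G_{\widetilde F}\to\mathbf T$ of dimension $4^d$. Each $g$ is killed on $V$ by its characteristic polynomial for $\theta$. At classical points, and hence in $\mathbb T$,
$$\theta(g)^2=\varepsilon(g)^{-3d}\prod_\tau\Big(1+\operatorname{tr}r^\tau(g)+\operatorname{tr}{\textstyle\bigwedge^2}r^\tau(g)\Big).$$
The right side equals $(\operatorname{tr}W(g))^2$. We also have $\theta\equiv\operatorname{tr}W\pmod{\mathfrak n}$. Choose $\Gamma$ so small that $\operatorname{tr}W$ is a unit on it. Then $\theta=\operatorname{tr}W$ on $\Gamma$.

By Lemmas 4.2.2 and 4.3.1, $V$ is a sum of copies of $W$ at each minimal prime of $\mathbb T$. As $V$ is torsion-free, $\mathbb T[\Gamma]$ acts on $V$ through its image $\mathcal A$ in $\mathrm{End}_{\mathbb T}(W)$.

Let $\mathfrak q\subset\widehat\Lambda$ have height one. Lemma 4.2.2, Burnside's theorem and Nakayama's lemma give $\mathcal A_{\mathfrak q}=\mathrm{End}_{\mathbb T}(W)_{\mathfrak q}$. So $V^{**}=\bigcap V_{\mathfrak q}$ is a module over the full matrix algebra $\mathrm{End}_{\mathbb T}(W)\otimes\mathbb T^{**}$. Morita equivalence gives the result. ∎

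### 4.4. Proof of Theorem 4.1.1

A subscript $C$ denotes base change to $\Lambda_C$. A subscript $\kappa$ denotes the summand on which $\Theta-\kappa$ is topologically nilpotent.

By (H2), $\widehat{\mathcal D}=(H^n(P)\otimes\Lambda_C)_\kappa$. This module is reflexive by Proposition 3.2.1(1). So it contains $V_{C,\kappa}$ together with its reflexive hull:
$$V_{C,\kappa}\subset W_{C,\kappa}\otimes N_C\subset\widehat{\mathcal D}.$$
The Sen operator on the middle term is $\Theta_W\otimes1$. From now on we extend the scalars of $W$ to $\mathbb T^{**}$.

By Lemma 4.2.1 and (2.1.1), $\Theta_W$ is triangular, with the distinct diagonal entries $\boldsymbol\kappa_w$. The product of the last quotients of the flags gives a surjection
$$e^*:W_{C,\kappa}\to\mathbb T^{**}_C,\qquad e^*\Theta_W=\boldsymbol\kappa_1e^* .$$

Consider $\varphi$ on $W_{C,\kappa}\otimes N_C$. Over the fraction field of $\Lambda_C$, Proposition 3.2.1(3) shows that its kernel is the sum of the eigenspaces other than that of $\boldsymbol\kappa_1$. The same is true of $e^*\otimes1$. Both maps have torsion-free targets, so they have the same kernel. We may therefore identify $N_C$ with a submodule of $\widehat{\mathcal M}$ in such a way that
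$$\varphi(y\otimes m)=e^*(y)\,m .$$

By Proposition 3.2.1(2), $\widehat{\mathcal S}=\varphi(V_{C,\kappa})$. This is a free submodule of $N_C$ of full rank, so it is nonzero. Being reflexive and stable under $\mathbb T$, it is stable under $\mathbb T^{**}_C$.

Let $\mathfrak j$ be the Jacobson radical of $\mathbb T^{**}_C$. Choose $m\in\widehat{\mathcal S}$ whose image $f$ in $\widehat{\mathcal S}/\mathfrak a=\mathcal S(E)$ is nonzero and killed by $\mathfrak j$. Choose $e\in W_{C,\kappa}$ with $e^*(e)=1$.

Since $\rho$ is Hodge–Tate, $\Theta_W$ is semisimple modulo $\mathfrak j$. Hence $(\Theta_W-\kappa)e\in\mathfrak jW_{C,\kappa}$, and
$$(\Theta-\kappa)(e\otimes m)\in W_{C,\kappa}\otimes\mathfrak jm\subset\mathfrak a\widehat{\mathcal D}.$$
So the image $x\in\mathcal D(E)$ of $e\otimes m$ satisfies $\Theta x=\kappa x$ and $\varphi(x)=f$. By Theorem 3.3.1, $f$ is a classical form of weight $2$. It is killed by $\mathfrak n$, so it has the Hecke eigenvalues of $\rho$.

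Suppose that $f$ is not cuspidal. Then a Siegel operator sends it to a nonzero Hilbert modular form of weight $2$. Comparing Hecke eigenvalues gives $r(\rho)\cong\psi\oplus\psi^{-1}\oplus\mathrm{ad}^0\rho_g$, for a character $\psi$ and a Hilbert eigenform $g$. This contradicts irreducibility, so $f$ is cuspidal.

By (A3), there is a $\pi$ of weight $2$ with
$$\textstyle\bigwedge^2\rho_\pi\cong\omega_\pi\varepsilon^{-1}\otimes(1\oplus r(\rho)),\qquad \rho_\pi\otimes\rho_\pi^\vee\cong\rho\otimes\rho^\vee .$$
Thus $\rho_\pi$ is irreducible and symplectic, and $r(\rho_\pi)\cong r(\rho)$. So $\rho_\pi\cong\rho\otimes\chi$ with $\chi^2=\omega_\pi$. Twisting $\pi$ by the finite order character $\chi^{-1}$ completes the proof. ∎

## 5. An ordinary modularity lifting theorem

We now use lifting theorems for unitary groups to verify hypothesis (3) of Theorem 4.1.1.

### 5.1. Solvable descent

**Lemma 5.1.1.** *Let $F'/F$ be a solvable Galois extension of totally real fields, and let $\rho$ have multiplier $\varepsilon^{-1}$. If $\rho|_{G_{F'}}$ is irreducible and modular, then $\rho$ is modular.*

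*Proof.* We may assume that $F'/F$ is cyclic of prime degree, cut out by a character $\chi$. The cuspidal representation $\Pi'$ of $\mathrm{GL}_4/F'$ attached to $\rho$ is Galois invariant, so it descends to a cuspidal $\Pi$ [AC89].

The function $L(s,\Pi',\wedge^2)=\prod_iL(s,\Pi,\wedge^2\otimes\chi^i)$ has a pole at $s=1$, so one of its factors does. By (A1), $\Pi$ is the transfer of some $\pi$ of weight $2$. The representations $\rho_\pi$ and $\rho$ agree and are irreducible on $G_{F'}$. So they differ by a power of $\chi$, and we twist $\pi$ accordingly. ∎

### 5.2. Lifting in regular weight

Identify $\mathrm{GSp}_4(\mathbf F_2)$ with $S_6$ as in [BCGP25, §8.1]. Let $A_5(b)\subset S_5(b)$ be the standard subgroups fixing a letter. We consider $\bar\rho$ of multiplier $\bar\varepsilon^{-1}$ satisfying one of the following conditions.

- **(a)** $p$ is odd and $\mathrm{Sp}_4(\mathbf F_p)\subset\bar\rho(G_F)\subset\mathrm{GSp}_4(\mathbf F_p)$. Moreover, over some solvable totally real Galois extension $F_1/F$, we have $\bar\rho|_{G_{F_1}}\cong\bar\rho_{\pi_1}$ for an ordinary $\pi_1$ with $\omega_{\pi_1}=1$, which is either regular or of weight $2$.
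- **(b)** $p=2$, the image of $\bar\rho$ is $A_5(b)$ or $S_5(b)$, and every complex conjugation maps to a double transposition.

Let $R^{\rm univ}$ be the universal ring for deformations of $\bar\rho$ which have multiplier $\varepsilon^{-1}$ and are unramified outside $S$.

Let $R$ be a finite $R^{\rm univ}$-algebra which is a domain of characteristic zero. Suppose given characters $\chi_{v,j}:G_{F_v}\to R^\times$ for $v\mid p$, such that every $\overline{\mathbf Q}_p$-point of $R$ is ordinary with these diagonal characters. By class field theory, their restrictions to inertia make $R$ a $\Lambda$-algebra. We normalize this structure so that points over a dominant weight $\lambda$ have weight $\lambda$.

**Proposition 5.2.1.** *Under (a) or (b), $R$ is finite over $\Lambda$. Each of its points of sufficiently regular weight is $\rho_\pi$ for an ordinary regular $\pi$ with $\omega_\pi=1$.*

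*Proof.* Suppose first that (a) holds. We reduce to the case that $\pi_1$ is regular. If $\pi_1$ has weight $2$, then Proposition 3.2.1(2) and (4), applied over $F_1$, show that $\rho_{\pi_1}$ lies in a Hida family. A classical point on a component through it gives an ordinary regular $\pi_1'$ with the same residual five-dimensional representation. That representation is irreducible, so $\bar\rho_{\pi_1'}$ is a twist of $\bar\rho|_{G_{F_1}}$. After twisting $\pi_1'$ the two agree. The central character then has $p$-power order, and a further twist makes it trivial.

Choose a solvable CM Galois extension $L/F$ containing $F_1$, with $L\not\subset L^+(\zeta_p)$. Extend $(\bar\rho\otimes\bar\varepsilon^{-1})|_{G_L}$ to $\bar r:G_{L^+}\to\mathcal G_4(\overline{\mathbf F}_p)$ as in [BCGP25, §5.1].

We apply Thorne's ordinary theorems [Tho12, §§8–9], with the correction in [Tho17, §7]. After a further solvable extension, they say that the ordinary deformation ring of $\bar r$ is finite over its weight algebra, and that its points of regular weight are automorphic. Beyond absolute irreducibility, their hypothesis on the image serves to produce Taylor–Wiles primes [Tho12, Prop. 4.4]. For this it suffices that:

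- the semisimple elements of $\bar\rho(G_{L(\zeta_{p^m})})=\mathrm{Sp}_4(\mathbf F_p)$ span the matrix algebra;
- $H^i(\Delta_m,\mathrm{ad}\,\bar r(1))=0$ for $i=0,1$ and all $m$, where $\Delta_m=\mathrm{Gal}(L(\bar\rho,\zeta_{p^m})/L^+)$.

The first condition holds because $\mathrm{Sp}_4(\mathbf F_p)$ contains the absolutely irreducible $2$-group $Q_8\circ D_8$.

For the second, our choice of $L$ makes $\mathrm{Gal}(L/L^+)$ a direct factor of $\Delta_m$. Its generator acts on $\mathfrak{gl}_4$ by $X\mapsto-J^{-1}X^tJ$, where $J$ is the symplectic form. This is $+1$ on $\mathfrak{sp}_4$ and $-1$ on a complement, so the complement has no cohomology. On $\mathfrak{sp}_4$, the normal subgroup $\mathrm{Sp}_4(\mathbf F_p)$ has $H^0=H^1=0$ [BCGP21, Lem. 7.5.15]. This proves the second condition.

For $p=3$, the group $\mathrm{Sp}_4(\mathbf F_3)$ is not adequate in $\mathrm{GL}_4$ [BCGP25, §6.4]. The offending class lies in the complement just considered, so it does not contribute over $L^+$.

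Suppose now that (b) holds. By [BCGP25, Lem. 8.3.1], $\bar\rho$ is ordinarily automorphic in regular weight over a solvable CM extension $L/F$, with image $A_5(b)$ there. By [BCGP25, Prop. 8.2.5], it is nearly adequate and strongly residually odd, and its image contains a regular semisimple element. Both results are stated for arbitrary totally real fields. After enlarging $L$, [BCGP25, Thm. 5.7.14] gives the same two conclusions as in case (a).

In either case we enlarge $L$ so that $\bar\rho$ is trivial at the places above $p$, and all its lifts are unipotently ramified at the other places of $S$. Restriction to $G_{L^+}$ gives a map from the universal unitary deformation ring to $R$. The $\overline{\mathbf Q}_p$-points of $R$ are dense and ordinary, so this map factors through the ordinary quotient. It is finite by the argument of [BLGGT14, Lem. 1.2.3], which applies also to $p=2$ [BCGP25, §7.5]. Hence $R$ is finite over $\Lambda$.

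A point of regular weight is automorphic over $L$, and hence on $\mathrm{GL}_4/F$ [BLGGT14, Lem. 2.2.2]. It has symplectic type, by the sign argument of [BCGP25, Prop. 7.5.3]. We conclude by (A1) and (A2). ∎

### 5.3. Lifting in weight 2

**Theorem 5.3.1.** *Let $F$ be totally real and $p$ any prime. Let $\rho:G_F\to\mathrm{GSp}_4(\mathcal O)$ be unramified almost everywhere, with multiplier $\varepsilon^{-1}$. Assume that:*

1. *the Zariski closure of its image contains $\mathrm{Sp}_4$;*
2. *it is ordinary of weight $2$ and distinguished at each $v\mid p$;*
3. *$\bar\rho$ satisfies (a) or (b).*

*Then $\rho$ is modular.*

*Proof.* For each $v\mid p$, choose a quadratic extension of $F_v$ on which $\chi_1/\chi_2$ stays nontrivial; at most one quadratic extension fails. Realize these by a totally real quadratic extension of $F$. The hypotheses persist over it. By Lemma 5.1.1 we may therefore assume that $[F_v:\mathbf Q_p]\ge2$ for all $v\mid p$. By Theorem 4.1.1, it suffices to place $\rho$ in a Hida family.

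Let $\mathcal X$ be the projective $R^{\rm univ}$-scheme parametrizing a stable symplectic flag at each $v\mid p$. The representation $\rho$ with its flags is a point $y\in\mathcal X(E)$. Let $\mathrm{ad}=\mathfrak{sp}_4(E)$, and let $\mathfrak b_v\subset\mathrm{ad}$ be the stabilizer of the flag at $v$. The tangent and obstruction spaces at $y$ are $H^1$ and $H^2$ of
$$\mathrm{Cone}\Big(R\Gamma(G_{F,S},\mathrm{ad})\to\bigoplus_{v\mid p}R\Gamma(G_{F_v},\mathrm{ad}/\mathfrak b_v)\Big)[-1].$$

This complex has $H^0=0$. Its $H^3$ vanishes by Poitou–Tate duality, since $H^0(G_F,\mathrm{ad}(1))=0$. Each complex conjugation has a six-dimensional $(-1)$-eigenspace on $\mathrm{ad}$, and $\dim\mathrm{ad}/\mathfrak b_v=4$. The Euler characteristic formulas then give
$$h^1-h^2=6d-4d=2d .$$
So some reduced irreducible component $\mathcal X'$ has dimension at least $2d$ at $y$.

Put $R=\mathcal O(\mathcal X')$. This is a domain, finite over $R^{\rm univ}$, and it carries the characters $\chi_{v,j}$. The map $\mathcal X'\to\mathrm{Spec}\,R$ is proper and surjective, so every $\overline{\mathbf Q}_p$-point of $R$ is ordinary. The map is quasi-finite at $y$, because $\rho$ is distinguished and so has finitely many stable flags. Thus $\dim R[1/p]\ge2d$. By Proposition 5.2.1, $R$ is finite over $\Lambda$, and so $\Lambda\to R$ is injective.

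The points of $R$ of sufficiently regular weight come from ordinary representations $\pi$, whose ordinary characters are trivial on $T_0$. Their conductors away from $p$ are bounded. Choosing the generic members of the local packets, we can give them a common tame level [RS07]. Finitely many translates of $G(\mathbf A)$ detect all cusp forms of this level and trivial central character. So, after shrinking $K^p$ and enlarging $S$ independently of $\pi$, each $\pi$ contributes to the ordinary cuspidal cohomology of $G$.

The points with weight in $\Omega$ are dense in $\mathrm{Spec}\,R$, and they are classical points of $\mathbf T$. So the map $\mathbf H\otimes\Lambda\to R$ defined by the universal representation factors through $\mathbf T$. Specializing at $y$ shows that $\rho$ lies in a Hida family. ∎

## 6. The 2–3 switch

### 6.1. An auxiliary Jacobian

The following construction is that of [BCGP25, §9.4], with a solvable extension in place of the local analysis made there.

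**Lemma 6.1.1.** *Let $\bar\rho:G_F\to\mathrm{GSp}_4(\mathbf F_3)$ have multiplier $\bar\varepsilon^{-1}$. There are a solvable totally real Galois extension $F_1/F$ and a genus two Jacobian $B/F_1$ such that:*

1. *$\bar\rho_{B,3}\cong\bar\rho|_{G_{F_1}}$;*
2. *$B$ has good ordinary reduction above $2$ and $3$, and is distinguished above $2$;*
3. *$\bar\rho_{B,2}$ satisfies (b).*

*Proof.* Consider the curves
$$X_2:\ y^2+(x^3+1)y=x^2+x,\qquad X_3:\ y^2=x^5+2x+1 .$$
Each has a rational Weierstrass point, and $X_\ell$ has good ordinary reduction at $\ell$ [BCGP25, §§9.1, 9.3].

The Frobenius polynomial of $X_2$ at $2$ is the irreducible polynomial $x^4+2x^3+3x^2+4x+4$. By [HZ02, Thm. 6], a simple ordinary surface over $\mathbf F_q$ with polynomial $x^4+ax^3+bx^2+\cdots$ is absolutely simple unless $a^2\in\{0,\ q+b,\ 2b,\ 3b-3q\}$. Here $4\notin\{0,5,6,3\}$. So the Frobenius polynomial is irreducible over every finite extension of $\mathbf F_2$, and $\mathrm{Jac}(X_2)$ is distinguished over every finite extension of $\mathbf Q_2$.

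By [CHT08, Lem. 4.1.2], choose $F_1$ so that $\bar\rho$ and $\mathrm{Jac}(X_\ell)[3]$ are both trivial over each completion above $\ell$, for $\ell=2,3$.

Let $Z/F_1$ be the moduli space of genus two curves with a Weierstrass point and a symplectic isomorphism $\mathrm{Jac}[3]\cong\bar\rho^\vee$. It is smooth and rational over $F_1$ ([BCGP21, Thm. 10.2.3]; [BCGP25, §9.2]). It has the following local points.

- At a place above $\ell\in\{2,3\}$, take the curve $X_\ell$.
- At a real place, take $y^2=g(x)$ with $g$ a separable quintic having exactly one real root. This gives a point of $Z$, because all involutions of multiplier $-1$ are conjugate under $\mathrm{Sp}_4(\mathbf F_3)$.

Points near these have the same reduction above $6$. For them, complex conjugation acts on the Weierstrass points as a double transposition. The $S_5$-cover of $Z$ given by ordering the other Weierstrass points is geometrically connected. Hilbert irreducibility with weak approximation [Ser08, §§3.4–3.5] now gives the required point of $Z(F_1)$. ∎

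### 6.2. Proofs of Theorems A and B

*Proof of Theorem B.* The group $\mathrm{Sp}_4(\mathbf F_3)$ acts absolutely irreducibly on $\mathfrak{sp}_4$, so $\rho(G_F)$ does too. The image of $r(\rho)$ is infinite, since it has a nonzero Hodge–Tate weight. Hence the Zariski closure of $\rho(G_F)$ contains $\mathrm{Sp}_4$.

Take $B/F_1$ from Lemma 6.1.1. As $\mathrm{Sp}_4(\mathbf F_3)$ is perfect, it is contained in the image of $\bar\rho_{B,3}$. The same argument then shows that $\rho_{B,3}$ has dense image, so $\mathrm{End}(B_{\overline F})=\mathbf Z$. By Serre's open image theorem for such surfaces [Ser00], the closure of the image of $\rho_{B,2}$ contains $\mathrm{Sp}_4$.

Theorem 5.3.1 with $p=2$ shows that $\rho_{B,2}\cong\rho_{\pi_1}$ for some $\pi_1$ of weight $2$. By Chebotarev's theorem, the $3$-adic representation of $\pi_1$ is $\rho_{B,3}$.

Let $v\mid3$. By (A1), applied $2$-adically, the semisimplified parameter of $\pi_{1,v}$ is that of $B$. This parameter is unramified and pure, so $\pi_{1,v}$ is an irreducible unramified principal series. It is ordinary because $B$ is. Thus $\bar\rho$ satisfies (a), and Theorem 5.3.1 with $p=3$ shows that $\rho$ is modular. ∎

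*Proof of Theorem A.* At $v\mid3$, the representation $\rho_{A,3}=H^1(A_{\overline F},\mathbf Q_3)$ has an unramified Lagrangian subrepresentation. Frobenius acts on it with the two unit roots as eigenvalues, and these are distinct. So Theorem B gives $\pi$ with $\rho_\pi\cong\rho_{A,3}$. By (A1), $\pi$ transfers to a cuspidal $\Pi$.

It remains to compare the local factors at every finite place $v$. Applying (A1) at a prime not below $v$ shows that the local parameters of $A$ and $\Pi$ agree up to semisimplification. The first is pure and the second is generic, so their monodromy operators also agree, as explained in [BCGP25, §1.8]. ∎

## 7. Complements

### 7.1. Other abelian varieties

Theorem B does not require good reduction. Combined with Lemma 5.1.1 and [CHT08, Lem. 4.1.2], it allows hypothesis (2) of Theorem A to be weakened. It suffices that, for each $v\mid3$, the representation $\rho_{A,3}$ be ordinary of weight $2$ and distinguished over some finite Galois extension of $F_v$.

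Theorem B also applies in higher dimension.

**Corollary 7.1.1.** *Let $A/F$ be an abelian variety of dimension $2g$, with an action over $F$ of the integers of a totally real field $K$ of degree $g$. Suppose that for some prime $\mathfrak p\mid3$ of $K$, the representation $\rho_{A,\mathfrak p}:G_F\to\mathrm{GSp}_4(K_{\mathfrak p})$ satisfies the hypotheses of Theorem B. Then $L(s,H^1(A))$ is a product of $g$ cuspidal automorphic $L$-functions of degree four. In particular it is entire.*

*Proof.* Theorem B gives a $\pi$ of weight $2$. Holomorphic cusp forms of weight $2$ have a rational structure, so the Galois conjugates of $\pi$ exist. They match the $g$ constituents of the compatible system of $A$. The local factors agree as in the proof of Theorem A. ∎

### 7.2. What remains

**Corollary 7.2.1.** *Let $A$ be an abelian surface over a totally real field $F$, with $\mathrm{End}(A_{\overline F})=\mathbf Z$ and with a polarization of any degree. There is a set of primes $p$ of positive density with the following property. If, over some solvable totally real Galois extension of $F$, the representation $\bar\rho_{A,p}$ arises from an ordinary regular $\pi$ with $\omega_\pi=1$, then $A$ is modular.*

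*Proof.* By [Ser00] and [BCGP21, Lem. 9.2.5], there is a set of odd primes $p$ of positive density for which $\bar\rho_{A,p}$ is surjective and $A$ is ordinary and distinguished at all $v\mid p$. Apply Theorem 5.3.1. ∎

For $F=\mathbf Q$ a reduction of this kind is [BCGP25, Lem. 10.4.1]. We do not know how to verify its hypothesis for large $p$. Our use of $p=3$ in its place accounts for both hypotheses of Theorem A.
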